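# Cyclic base change and the categorical local Langlands conjecture for parameters of Langlands–Shahidi type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a quasi-split reductive group over a $p$-adic field. We prove the categorical conjecture of Fargues–Scholze with $\overline{\mathbb Q}_\ell$-coefficients over the locus of parameters of Langlands–Shahidi type, with no hypothesis on $p$ or on the type of $G$. In particular, every supercuspidal $L$-parameter is the parameter of exactly one generic representation, and its fibre is indexed by the irreducible representations of its centralizer. The main tool is a compatibility of excursion operators with cyclic base change, including wildly ramified base change. We derive it from a Hitchin fibration on the Fargues–Fontaine curve.

**Contents.** 1. Introduction. 2. Spectral preparations. 3. Geometric preparations. 4. Base change for excursion operators. 5. The case of irreducible parameters. 6. The case of reducible parameters of Langlands–Shahidi type. 7. Application to supercuspidal $L$-packets.

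## 1. Introduction

Let $E$ be a finite extension of $\mathbb Q_p$ and let $G$ be a quasi-split connected reductive group over $E$, with a Whittaker datum $(U,\psi)$. The building blocks of the local Langlands correspondence are the irreducible, or supercuspidal, parameters $\varphi\colon W_E\to{}^LG$. These are the ones that factor through no proper parabolic. Such a parameter should belong to exactly one $\psi$-generic representation of $G(E)$, and its packet should be indexed by the irreducible representations of its centralizer $S_\varphi$. For $G=\mathbb G_m$ this is local class field theory.

Fargues and Scholze [FS] attach a semisimple parameter to every irreducible smooth representation, but their construction gives no control over the fibres. That control is the content of their categorical conjecture. It concerns the spectral action of $\operatorname{QCoh}(\mathrm{Par}_G)$ on $\mathcal D(\mathrm{Bun}_G)$ and the sheaf $\mathcal W=i_{1!}\operatorname{c-ind}_{U(E)}^{G(E)}\psi$. The parameters of Langlands–Shahidi type (Definition 2.1) form an open locus containing all irreducible parameters. There the conjecture takes the following form.

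**Conjecture 1.1** ([FS, Chapter X], [Zou26, §6]). The functor
$$-*\mathcal W\colon \operatorname{QCoh}(\mathrm{Par}_G^{\mathrm{LSt}})\to\mathcal D^{\mathrm{LSt}}(\mathrm{Bun}_G)$$
is an equivalence.

We prove it for all groups.

**Theorem 1.2** (Section 7). Let $G$ be any quasi-split connected reductive group over $E$, let $\ell\ne p$, and take coefficients in $\overline{\mathbb Q}_\ell$.

1. Conjecture 1.1 holds.
2. Let $b$ be basic. An irreducible representation of $G_b(E)$ with parameter of Langlands–Shahidi type is supercuspidal if and only if its parameter is irreducible.
3. The semi-orthogonal decomposition of $\mathcal D^{\mathrm{LSt}}(\mathrm{Bun}_G)$ splits. A sheaf supported at $\varphi$ on which the torus $S_\varphi^\circ$ acts through the conjugates of a character $\nu$ is sent to the strata with Newton point $\nu$.

The splitting in (3) was conjectured by Hamann, see [Zou26, §6]. In classical terms we obtain the following.

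**Theorem 1.3** (Theorem 7.1). Every irreducible parameter $\varphi$ is the Fargues–Scholze parameter of exactly one $\psi$-generic irreducible representation of $G(E)$. The pairs $(b,\pi)$, with $b\in B(G)$ basic and $\pi$ an irreducible representation of $G_b(E)$ with parameter $\varphi$, are in canonical bijection with $\operatorname{Irr}(S_\varphi)$.

Zou proved Conjecture 1.1 for tori and for $\mathrm{GL}_n$, and showed that it passes to quotients by suitable central tori, which gives $\mathrm{PGL}_n$ [Zou26]. Hansen and Mann [HM26] prove the full categorical conjecture for $\mathrm{GL}_n$ assuming a compatibility with Eisenstein series. Their program for other groups takes as input a classical correspondence matched with that of [FS]. Global methods provide such a matching for many classical groups [DHKZ26].

For general groups, the existing results are limited to tame situations. If $G$ is tamely ramified and $p$ does not divide the order of the Weyl group, Cotner and Feng [CF26] prove finiteness of the fibres and surjectivity onto inertial parameters; see also [T26]. They point to base change of degree $p$ as the main obstacle in the wild case. To my knowledge, no form of Theorem 1.3 was known for $F_4,E_6,E_7,E_8$ in small residue characteristic.

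Our proof is local and uses no construction of supercuspidal representations. We restrict $\varphi$ along a tower of cyclic extensions until it becomes reducible, treat the reducible parameter by induction on Levi subgroups, and descend. This plan is familiar from $\mathrm{GL}_n$ [Sch13] and was proposed over function fields in [BHT25], where base change comes from a global trace formula. Here it comes from Theorem 4.6, which also yields the following identity. Divisible extensions are defined in Definition 2.3; every cyclic extension becomes divisible after an unramified one.

**Theorem 1.4** (Corollary 7.2). Let $G$ be semisimple and simply connected, let $E'/E$ be a divisible cyclic extension with generator $\sigma$, and let $\varphi$ be irreducible. The stable character of the packet of $\varphi$ satisfies Shintani's identity with a $\sigma$-twisted virtual character of $G(E')$ with parameter $\varphi|_{W_{E'}}$.

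The method is as follows. The trace of a Hecke operator on $\mathcal D(\mathrm{Bun}_G)$ is the cohomology of a stack of multiplicative Higgs bundles. Its $\sigma$-twisted trace over $E'$ is the cohomology of a second stack over the same Hitchin base. The two stacks differ by a torsor of finite order under a Picard sheaf. On the stable part of the cohomology the Picard sheaf acts unipotently, so this torsor has no effect.

The Hitchin picture and the Picard action are adapted from [Ngô10], [FN11], and the affine Weyl group action and its comparison with the Picard action from [Yun11], [Yun14]. Additive Higgs bundles on the Fargues–Fontaine curve appear in [Fon26]. The link between Hecke eigenvalues and stability is due to Fu [Fu24], building on [HKW22]. The degree operator of Section 6 was suggested by the flat connection in [GLC4].

**Remark 1.5.** The conjecture in [Zou26, §6] also allows integral coefficients and fields of positive characteristic, and it predicts $t$-exactness. These are not treated here.

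### Notation

- $\Lambda=\overline{\mathbb Q}_\ell$, identified with $\mathbb C$. The parameter of a complex representation does not depend on $\ell$ [Sch25, Theorem 1.1].
- $\mathcal D(-)$ is the six-functor formalism obtained from [Sch25] by étale realization, as in [Zou26]. With torsion coefficients it consists of overconvergent étale sheaves.
- $\Gamma$ is the Galois group of $E$, $T$ is the abstract Cartan of $G$, and $\Omega$ is the absolute Weyl group. We put $\bar S_\varphi=S_\varphi/Z(\check G)^\Gamma$.
- $X_S$ is the Fargues–Fontaine curve, regarded as a scheme when $S$ is affinoid. $\mathcal S_V$ is a Satake sheaf and $T_V$ its Hecke operator.
- $i_{b!}$ is renormalized so as to preserve parameters [FS, Theorem IX.7.2], [HM26]. Signs are chosen so that a representation of highest weight $\mu$ raises Newton points by at most $\mu$.
- We use freely that parameters are compatible with twisting, central characters, parabolic induction, and maps inducing isomorphisms of adjoint groups [FS, Theorem I.9.6].

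## 2. Spectral preparations

**Definition 2.1.** A semisimple parameter $\varphi$ is of *Langlands–Shahidi type* if $S_\varphi^\circ$ is a torus and $H^2(W_E,\check{\mathfrak g})=0$.

If $\varphi$ is irreducible in a Levi $M$, this says that $R\Gamma(W_E,\check{\mathfrak g}/\check{\mathfrak m})=0$, which is the definition in [Zou26]. The condition is inherited by every Levi through which $\varphi$ factors.

**Lemma 2.2.** Let $\tilde Y\subset\mathrm{Par}_M$ be the open locus of irreducible parameters that are of Langlands–Shahidi type for $G$. Its image $Y\subset \mathrm{Par}_G$ is the preimage of an open subset of the coarse moduli space. The map $\tilde Y\to Y$ is a torsor under $\Omega_M=N_G(M)(E)/M(E)$.

*Proof.* The map is étale, because its tangent complex is $R\Gamma(W_E,\check{\mathfrak g}/\check{\mathfrak m})$. So $Y$ is open and consists of semisimple parameters. Being open, it contains every parameter whose semisimplification it contains. An isomorphism in $Y$ between two points of $\tilde Y$ normalizes $S_\varphi^\circ=Z(\check M)^{\Gamma,\circ}$, hence ${}^LM$. Thus $\tilde Y\times_Y\tilde Y=\Omega_M\times\tilde Y$. ∎

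**Definition 2.3.** A cyclic extension $E'/E$, given by $\chi\colon W_E\twoheadrightarrow\mathbb Z/r$, is *divisible* if $\chi$ lifts to a homomorphism $\tilde\chi\colon W_E\to\mathbb Z/\tilde r$, where $\tilde r=r|\Omega|$.

**Lemma 2.4.** Let $G\neq1$ be semisimple and $\varphi$ irreducible. There is a tower $E=E_0\subset\dots\subset E_k$ of divisible cyclic extensions such that $\varphi$ is irreducible over $E_i$ for $i<k$, and is reducible of Langlands–Shahidi type over $E_k$.

*Proof.* Unramified extensions are divisible. Given any $\chi$, choose an unramified extension $F/E$ such that the norm to $E$ kills $\mu_{|\Omega|}(F)$. The character of $F^\times$ induced by $\chi$ is then trivial on $\mu_{|\Omega|}(F)$, so it is the $|\Omega|$-th power of a character of finite order. Hence $\chi$ becomes divisible over $F$.

The parameter $\varphi$ has finite image in the finite form of ${}^LG$, and local Galois groups are solvable. So some tower of divisible cyclic extensions trivializes $\varphi$. Stop at the first field over which it is reducible, and call the restriction $\varphi'$. The connected reductive group $S_{\varphi'}^\circ$ has a finite order automorphism with finitely many fixed points, so it is a torus. The group $H^2$ vanishes by Tate duality, since the image is finite. ∎

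Let $E'/E$ be cyclic of degree $r$ with generator $\sigma$. Primes refer to objects over $E'$; the Whittaker character is $\psi\circ\mathrm{Tr}$. Put
$$\tilde W=W_E\times_{\mathbb Z/r}\mathbb Z,\qquad s=(1,r)\in\tilde W,\qquad H'=H^0\operatorname{Tr}\big(\sigma,\mathcal D(\mathrm{Bun}_G')\big).$$
The cocenter of $C_c^\infty(G(E')\sigma)$ maps to $H'$. The fixed-point stack of $\sigma$ on $\mathrm{Par}'_G$ is $Z^1(\tilde W,\check G)/\check G$. The spectral action is $\sigma$-equivariant, and the formalism of traces [GKRV22] gives the following.

- **(T1)** Functions on $Z^1(\tilde W,\check G)/\check G$ act on $H'$. An excursion operator acts by creation, the action of $\tilde W^I$ on $\operatorname{Tr}(\sigma T_V)$, and annihilation. The action of $\tilde W^I$ is generated by that of $W_{E'}^I$ and by the *partial Frobenius* maps, which move one Hecke operator once around the trace.
- **(T2)** The $\sigma$-equivariant functor $\prod_{j\in\mathbb Z/r}T_{V,\sigma^jx}$ acts on $H'$ by the function $\operatorname{tr}(s\,|\,V)$.
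- **(T3)** Over a $\sigma$-stable open set where Conjecture 1.1 holds, $H'$ is the ring of functions on the fixed-point stack.

For $E'=E$ we have $\tilde W=W_E\times\mathbb Z$, and we write $H$ for $H'$.

Let $G$ be semisimple and simply connected, and let $\varphi$ be irreducible. Inflate $\varphi$ to $\tilde W$, so that $s\mapsto1$. Since $R\Gamma(W_E,\check{\mathfrak g})=0$, also $R\Gamma(\tilde W,\check{\mathfrak g})=0$. So this is an isolated reduced point of the fixed-point stack. Let $e$ be its idempotent.

**Lemma 2.5.** Suppose that $\varphi'=\varphi|_{W_{E'}}$ is of Langlands–Shahidi type and that Theorem 1.2 holds near $\varphi'$. Then there is a finite length complex $\Pi$ of representations of $G(E')\rtimes\langle\sigma\rangle$, with parameter $\varphi'$ and twisted character $\Theta'$, such that:

1. $R\mathrm{Hom}(\mathcal W',\Pi)=\Lambda$, with trivial action of $\sigma$;
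2. its class in $H'$ satisfies $e[\Pi]=[\Pi]$ and $\Theta'([\Pi])=|S_\varphi|$;
3. $eh'=|S_\varphi|^{-1}\Theta'(h')[\Pi]$ for all $h'\in C_c^\infty(G(E')\sigma)$.

*Proof.* Put $S'=S_{\varphi'}$ and $\mathfrak s=\operatorname{Lie}S'$. The parameter $\varphi$ makes the point $\varphi'\colon\operatorname{Spec}\Lambda\to\mathrm{Par}'_G$ Galois equivariant, and its formal neighbourhood is equivariantly $\hat{\mathfrak s}/S'$. The pushforward of $\Lambda$ along this point is $\mathcal O(S')$, placed at the origin.

Let $\Pi$ correspond to the summand $\mathcal O(\pi_0S')$. It is compact with finite-dimensional endomorphisms, so it has finite length. By Theorem 1.2(3) it is exactly the part of $\mathcal O(S')$ lying on the trivial stratum. Part (1) follows because $\mathcal W'$ corresponds to $\mathcal O$.

For a compact $P$ on the trivial stratum, $R\mathrm{Hom}(P,\Pi)$ is dual to the fibre of $P$ at $\varphi'$. So under (T3), $\Theta'$ is evaluation at $\varphi$.

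By the Koszul resolution, $[\Pi]$ is the function
$$\alpha\mapsto \operatorname{tr}(\alpha\,|\,\mathcal O(\pi_0S'))\cdot\det(1-\alpha\,|\,\mathfrak s),\qquad \alpha\in S'\sigma .$$
The first factor vanishes unless $\alpha$ is conjugate to $\sigma$ modulo $S'^\circ$. Since $\mathfrak s^\sigma=0$, all such $\alpha$ are conjugate to $\sigma$. The value at $\sigma$ is $|(\pi_0S')^\sigma|\cdot|(S'^\circ)^\sigma|=|S_\varphi|$. So $[\Pi]=|S_\varphi|\,e$, which gives (2) and (3). ∎

## 3. Geometric preparations

We need a form of Tsen's theorem. Fargues conjectured that the function field $K_C$ of $X_C$ is $C_1$; see [Bar22] for the prime-to-$p$ part of the Brauer groups of its finite extensions. We need the $p$-part as well, but we may enlarge the algebraically closed perfectoid field $C$.

**Lemma 3.1.** Let $D$ be a central simple algebra over a finite extension of $K_C$. Then $D\otimes_{K_C}K_{C'}$ is split for some extension $C'/C$.

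*Proof.* Enlarge $C$ so as to maximize the length of $D$ as a module over itself. This reduces us to a division algebra $D$, of degree $n$ over its center $F$, that remains a division algebra over every $K_{C'}$. Suppose $n>1$. Replace $E$ by an unramified extension of large prime degree. This preserves the hypothesis, and now $E$ contains $\mu=\mu_{\ell'}$ for a prime $\ell'\nmid 2np$.

Choose vector bundles $\mathcal V_1,\mathcal V_2$ on $X_C$ with generic fibres $D,F$, such that the reduced norm maps $\mathcal V_1$ to $\mathcal V_2$. For large $m$, the bundles $\mathcal V_1(m)$ and $\mathcal V_2(nm)$ have positive slopes. Their degrees are
$$d_1=mn^2[F:K_C]+O(1)\quad>\quad d_2=mn[F:K_C]+O(1).$$
Let $\Sigma_1,\Sigma_2$ be their Banach–Colmez spaces with the origin removed. By hypothesis the reduced norm gives a map $\Sigma_1\to\Sigma_2$. It is equivariant for the automorphism $\zeta\mapsto\zeta^n$ of $\mu$.

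A positive Banach–Colmez space of degree $d$ is cohomologically smooth of dimension $d$ and has trivial cohomology [FS, Propositions II.3.5, V.2.1]. So $\Sigma_i$ has the $\mathbb F_{\ell'}$-cohomology of a sphere of dimension $2d_i-1$. The group $\mu$ acts freely, so $\Sigma_i/\mu$ has finite cohomological dimension. By the Gysin sequence, $H^j(\mu,\mathbb F_{\ell'})\to H^j(\Sigma_i/\mu,\mathbb F_{\ell'})$ is therefore injective for $j<2d_i$ and zero for $j=2d_i$. Taking $j=2d_2$ gives a contradiction, as in the Borsuk–Ulam theorem. ∎

**Proposition 3.2.** Let $Z\to X_S$ be finite locally free and let $\mathcal A$ be an Azumaya algebra on $Z$. Then $v$-locally on $S$ we have $\mathcal A\cong\mathcal End(\mathcal V)$ for a vector bundle $\mathcal V$ on $Z$.

*Proof.* First let $S$ be a geometric point. After enlarging it, Lemma 3.1 and lifting of idempotents split $\mathcal A$ on a dense open subset. It is also split over the completed local rings at the remaining points, whose residue fields are algebraically closed. Splitting modules over an Artinian ring are unique up to isomorphism, so these modules glue.

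For general $S$, consider the $X_S$-scheme of $\mathcal A$-module quotients of $\mathcal A(-n)^{\oplus N}$ that are splitting modules. It is the Weil restriction of a Severi–Brauer scheme, hence smooth and quasi-projective. Its tangent bundle along a section $\mathcal V$ is a quotient of the pushforward of $\mathcal V(n)^{\oplus N}$.

By the Jacobian criterion [FS, Theorem IV.4.2], the sections along which the tangent bundle has positive slopes form a diamond that is cohomologically smooth over $S$. As $n$ and $N$ vary, these diamonds meet every point of $S$, by the first paragraph. Smooth maps are open, so they form a $v$-cover. ∎

Next let $\mathcal P$ be a sheaf of abelian groups on the $v$-site of a diamond $A$. Let $p\colon B\mathcal P\to A$ be its classifying stack, with section $o$. Take coefficients killed by a power of $\ell$. Call a bounded étale complex $K$ on $B\mathcal P$ *unipotent* if $\ell^k\mathcal P$ acts trivially on its cohomology sheaves for some $k$.

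**Lemma 3.3.** Let $K$ be unipotent. For $n$ a large power of $\ell$ there is an isomorphism $[n]^*K\cong p^*o^*K$ that is the identity along $o$. Any morphism of unipotent complexes commutes with given such isomorphisms after increasing $n$.

*Proof.* For every abelian group $P$ and every $j>0$, multiplication by $\ell$ induces zero on $H_j(P,\mathbb F_\ell)$. Indeed, colimits and the Künneth formula reduce this to cyclic groups. So $[\ell]$ acts nilpotently on each homology sheaf of the reduced bar complex $\tilde C$ of $\mathcal P$.

For bounded complexes $M,M'$ on $A$ we have
$$\operatorname{Hom}(p^*M,p^*M')=\operatorname{Hom}(M,M')\oplus\operatorname{Hom}(M\otimes\tilde C,M').$$
Only finitely many homology sheaves of $\tilde C$ contribute to the second summand, so $[\ell]^*$ is nilpotent on it. Thus every morphism between pullbacks becomes a pullback after applying $[n]^*$. This proves the second claim.

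The cohomology sheaves of $[\ell^k]^*K$ are pullbacks. Applying the second claim to the connecting maps of truncation triangles proves the first, by induction on the amplitude. ∎

## 4. Base change for excursion operators

In this section $G$ is semisimple and simply connected and $E'/E$ is divisible. We assume that $\ell$ is prime to $\tilde r$ and to the degree of the splitting field of $G$. Let $O$ be the ring of integers of a sufficiently large finite extension of $\mathbb Q_\ell$. Sheaves have coefficients in $\Lambda_m=O/\ell^m$, and all stacks are base changed to a fixed $C$. Constructions for $E'$ apply to $E'=E$, and then we drop the prime.

### Higgs stacks

Let $I$ be a nonempty finite set and $V$ a representation of $({}^LG)^I$. Let $\mathcal M'$ classify legs $y'\in(\mathrm{Div}^1_{E'})^I$, a $G$-bundle $\mathcal E$ on $X'_S=X_S\otimes_EE'$, and a modification $\delta\colon\sigma^*\mathcal E\dashrightarrow\mathcal E$ at $y'$, bounded by $V$.

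By the Künneth formula for $\mathrm{Bun}_G$ [Sch25, Proposition 3.2], $\operatorname{Tr}(\sigma T_V)$ is the $!$-pushforward of $\mathcal S_V$ from $\mathcal M'$ to the legs. It is pulled back from $[*/W_{E'}^I]$. To see this, apply [FS, Corollary IX.2.3] for $G\times G$ to the $!$-pushforward of $\Lambda_m$ along the graph of $\sigma$. Where the legs have distinct images in $X_S$, the partial Frobenius at $i$ is geometric. It modifies $\mathcal E$ at $y_i'$ by means of $\delta$, which moves that leg by $\sigma$.

Put $g=\delta^r$. Let $D\subset X_S$ be the image of the legs, and let $\mathfrak c=G/\!/G$, an affine space. The invariants of $g$ give a point $a\in\mathfrak c(X_S\setminus D)$ with bounded poles. Let $A\to(\mathrm{Div}_E^1)^I$ be the Banach–Colmez space of such $a$. Let $\mathcal F_V$ be the $!$-pushforward of $\mathcal S_V$ along $\mathcal M\to A$.

The complex $\mathcal F_V$ is bounded above. Indeed, over a stratum of $\mathrm{Bun}_G$ whose automorphism group has dimension $d$, the stack $\mathcal M$ is the quotient by that smooth group of a diamond of dimension at most $d$ plus a constant.

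### Springer operators

Fix a point $x$ of $X_C$ and keep the legs away from it. For a parahoric type $J$, let $\mathcal M'_J$ be the variant with $g$-stable parahoric structure at a point above $x$. This structure is transported to the other points above $x$ by $\delta$.

There is a map $\mathcal M'_J\to[L_J/L_J]$, where $L_J$ is the reductive quotient. The projection $q_J\colon\mathcal M'_\emptyset\to\mathcal M'_J$ is the pullback of the Grothendieck–Springer map. As in [Yun11], Springer theory for the groups $L_J$ gives an action of the affine Weyl group on the cohomology of $\mathcal M'_\emptyset$ relative to the Hitchin base. Its $\Omega$-invariants are the cohomology of $\mathcal M'$. So $R=\Lambda_m[X_*(T)]^\Omega$ acts on the latter. Let $\mathfrak m\subset R$ be the augmentation ideal.

Write $q\colon\mathcal M'_\emptyset\to\mathcal M'$. The ring $R$ is spanned by the operators
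$$b=q_!(1+s_{i_1})\cdots(1+s_{i_k})q^*,\qquad\text{of augmentation }\varepsilon(b)=2^k|\Omega|.$$

**Lemma 4.1.** The action of $b$ on $H'$ is the reduction of an operator defined over $O$. Over $\Lambda$ this operator is $\operatorname{tr}(s\,|\,V_b)$, for a representation $V_b$ of dimension $\varepsilon(b)$. The $V_b$ span the rational representation ring of $\check G$.

*Proof.* Consider the corresponding composite of pullbacks and pushforwards between stacks of parahoric bundles, with level at all points above $x$. The maps involved are smooth and proper, so each functor induces a map on traces. The units and counits are pulled back from classifying stacks of the $L_J$ and their Borel subgroups. By base change, the maps on traces are therefore induced by morphisms $\Lambda_m\to\mathrm{Spr}\to\Lambda_m$ on $[L_J/L_J]$, where $\mathrm{Spr}$ is the Grothendieck–Springer sheaf.

The first morphism is the unit. The composite is the Euler characteristic of the flag variety of $L_J$, which is invertible. Since $\operatorname{Hom}(\mathrm{Spr},\Lambda_m)$ is free of rank one, the second morphism is the sum over the Weyl group of $L_J$. So the composite functor induces $b$.

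At each point above $x$, the kernel of this functor is the pushforward of the constant sheaf from a Bott–Samelson variety of Euler characteristic $\varepsilon(b)$. Over $\Lambda$ it is a sum of even shifts of Satake sheaves. Now apply (T2). The last claim follows by triangularity of supports. ∎

Let $\mathcal J\to\mathfrak c$ be the regular centralizer. It maps to the centralizer of every element of $G$. Put $\tilde{\mathcal J}=\operatorname{Res}_{T/\mathfrak c}(T\times T)$. The norm over $\Omega$ is a homomorphism $\tilde{\mathcal J}\to\mathcal J$, because $\mathcal J$ is open in $\tilde{\mathcal J}^\Omega$ and $\tilde{\mathcal J}$ has connected fibres; see [Ngô10, §2.4] and, for groups, [Chi22, §2.4].

The tautological section $\theta$ of $\tilde{\mathcal J}$ acts as $g^{|\Omega|}$. Since $T$ is an induced torus, $\tilde{\mathcal J}=\operatorname{Res}_{Z/\mathfrak c}\mathbb G_m$ for a finite free cover $Z\to\mathfrak c$.

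**Lemma 4.2.** Let $a$ be a geometric point of $A$ and $H_a=H_c^*(\mathcal M_a,\mathcal S_V)$. The action of $R$ on $H_a$ does not depend on $x$. Let $\lambda$ be a cocharacter of $\mathcal J_a$ over the formal disc at a point $x\notin D$ with uniformizer $\xi$, and let $t_\lambda$ be modification at $x$ by $\lambda(\xi)$. Then $t_\lambda$ satisfies on $H_a$ a polynomial over $R$ that is congruent to $(t-1)^{|\Omega|}$ modulo $\mathfrak m$.

*Proof.* The operators exist in families over the complement of $D$ in the space of degree one divisors for the splitting field of $G$. This complement is connected, which proves the first claim.

On the fibre of $\mathcal E$ at $x$, the cocharacter $\lambda$ is central in the centralizer of the semisimple part of $g(x)$. This is clear for regular $g(x)$ and follows in general by density. So every $g$-stable Iwahori structure is $\lambda$-stable. Hence $\mathcal M_{\emptyset,a}$ is a disjoint union of open and closed substacks $\mathcal M^{\lambda'}$, indexed by the image $\lambda'$ of $\lambda$ in $X_*(T)$.

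Let $\lambda^+$ be the dominant index. The map $\mathcal M^{\lambda^+}\to\mathcal M_a$ is a pullback of the Grothendieck–Springer map for the centralizer of $\lambda$. So $H_a$ injects into $H^*_c(\mathcal M^{\lambda^+},\mathcal S_V)$.

If $\langle\alpha_i,\lambda'\rangle\ne0$, then on $\mathcal M^{\lambda'}$ the image of $g$ in $L_{\{i\}}$ is regular semisimple. In that case $s_i$ exchanges $\mathcal M^{\lambda'}$ and $\mathcal M^{s_i\lambda'}$, by passing to the other $\lambda$-stable Iwahori structure. A minimal gallery from the base alcove to its translate by $\lambda^+$ crosses only walls of this kind. So the translation $e^{\lambda^+}$ preserves the summand $H^*_c(\mathcal M^{\lambda^+},\mathcal S_V)$ and its complement, and it acts on this summand by $t_\lambda^{\pm1}$.

This translation satisfies $\prod_{w\in\Omega}(t-e^{w\lambda^+})$, whose coefficients are central and lie in $R$. Apply that relation to $q^*H_a$ and project to the summand. ∎

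### The Picard action

Choose operators $b_1,\dots,b_k$ that generate $R$, such that the $V_{b_j}$ generate the rational representation ring. Place them at distinct points $x_1,\dots,x_k$, so that they commute coherently. Let $K_V$ be the Koszul complex of the $b_j-\varepsilon(b_j)$ on $\mathcal F_V$, and define $K'_V$ in the same way. We truncate both in a degree so negative that $H^0$ of the pushforward to the legs is unaffected.

Let $\mathcal P$ be the $v$-sheaf on $A$ associated with the group of $\tilde{\mathcal J}_a$-torsors on $X_S\setminus D$, trivialized on the punctured formal neighbourhood of $D$ and on the formal discs at the $x_j$. By twisting and Beauville–Laszlo gluing, $\mathcal P$ acts on $\mathcal M$ and on its parahoric variants. The action preserves the maps to the local Hecke stack and to the $[L_J/L_J]$. So $K_V$ descends to $B\mathcal P$.

**Lemma 4.3.** $K_V$ is unipotent.

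*Proof.* Work at a geometric point $a$. Call a point of the curve good if it lies outside $D$ and the $x_j$, and the reduced cover $Z_a^{\mathrm{red}}$ is étale there. An element of $\mathcal P_a$ is a line bundle on $Z_a$ with trivializations. By weak approximation it is a sum of elements of three kinds:

- changes of trivialization at the $x_j$;
- elements $1+n$ at one point, with $n$ nilpotent at a good point or small at a point of $D$;
- elements $\lambda(\xi)$ at a good point.

Those of the first kind act trivially on $\mathcal M_a$. Those of the second kind are joined to the identity by the connected family $1+cn$, $c\in B_{\mathrm{dR}}^+$, so they act trivially on $H_a$.

The stalks of $K_V$ have filtrations of bounded length by subquotients of the Koszul homology of $H_a$, which is killed by $\mathfrak m$. By Lemma 4.2, each generator $t$ therefore satisfies $(t-1)^N=0$ on the stalks, with $N$ independent of $a$. Since $\ell^m=0$, a fixed power of $\ell$ kills the action of every generator, and hence of the commutative group $\mathcal P_a$. ∎

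Let $X''_S\to X_S$ be the $\mathbb Z/\tilde r$-torsor given by $\tilde\chi$. Let $A''\to A$ be the space of lifts of the legs to $X''_S$ such that legs with the same image in $X_S$ have the same lift. We pull back $\mathcal M$ and $\mathcal M'$ to $A''$.

Let $\mathcal T$ be the sheaf on $A''$ of pairs $(\mathcal Q,\beta)$. Here $\mathcal Q$ is a $\tilde{\mathcal J}_a$-torsor on the part of $X_S''$ over $X_S\setminus D$, and $\beta\colon\sigma^*\mathcal Q\cong\mathcal Q$ satisfies $\beta^{\tilde r}=\theta$. We include trivializations of $\mathcal Q$ near the lifted legs and near fixed lifts of the $x_j$, as for $\mathcal P$.

Where the legs are distinct, let $F_i$ be the automorphism of $\mathcal T$ that moves the $i$-th lift by $\sigma$ and transports its trivialization by $\beta$.

**Lemma 4.4.** $\mathcal T$ is a $\mathcal P$-torsor, and $\mathcal M'=\mathcal T\times^{\mathcal P}\mathcal M$. This identification respects $\mathcal S_V$ and the $b_j$, and $F_i$ induces the partial Frobenius. For $n\equiv1\pmod{\tilde r}$ there is a map $[n]\colon\mathcal T\to\mathcal T$, equivariant for multiplication by $n$ on $\mathcal P$, such that $[n]\circ F_i=F_i^n\circ[n]$.

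*Proof.* The pairs $(\mathcal Q,\beta)$ are the splitting modules of the cyclic algebra $(\tilde\chi,\theta)$ on $Z_a$. Extend $Z_a$ to a finite locally free cover of $X_S$, by twisting the members other than $1$ of a basis of $\mathcal O_Z$ by $\mathcal O(-ND)$ with $N$ large.

The lifts of the legs split the cyclic algebra on the punctured formal neighbourhood of $D$. Gluing in a matrix algebra therefore extends it to an Azumaya algebra. By Proposition 3.2 it has a splitting module $v$-locally. Near $D$ and the $x_j$, this module differs from the standard one by a line bundle, which is trivial locally on $S$. So $\mathcal T$ has local sections, and any two differ by a unique element of $\mathcal P$.

Given $(\mathcal E,g)$ and $(\mathcal Q,\beta)$, twist the pullback of $\mathcal E$ by $\mathcal Q$. Then $\beta$ induces a semilinear map $\delta$ with $\delta^{\tilde r}=g^{|\Omega|}$. Hence $\delta^rg^{-1}$ is a descent datum to $X'_S$, and on the descended bundle $\delta^r=g$. Extend this bundle over the lifted legs using the lattice of $\mathcal E$, and over their conjugates using $\delta,\dots,\delta^{r-1}$. Twisting by $\mathcal Q^{-1}$ inverts the construction. The stated compatibilities are immediate from it.

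The torsor $\mathcal Q^{\otimes\tilde r}$ with the descent datum $\beta^{\otimes\tilde r}\theta^{-1}$ defines a map $\mathcal T\to\mathcal P$, written $t\mapsto\tilde rt$. For $n=1+c\tilde r$ put $[n]t=t+c(\tilde rt)$. The map $F_i^{\tilde r}$ is translation by the element $p_i\in\mathcal P$ that changes the $i$-th trivialization by $\theta$, and likewise $\tilde r(F_it)=\tilde rt+p_i$. So $[n]F_it=F_i[n]t+cp_i=F_i^n[n]t$. ∎

### Orbital integrals

Let $V$ be trivial, and let $a\in\mathfrak c(E)$ be regular semisimple with centralizer $T_a$. Then
$$\mathcal M_a=\mathrm{Bun}_{T_a}=\coprod_{X_*(T_a)_\Gamma}[*/T_a(E)],$$
and $\mathcal M'_a$ is isomorphic to it by Lemma 4.4. The components of $\mathcal M_a'$ with Newton point zero are the $\sigma$-conjugacy classes in $G(E')$ with norm $a$. If $a$ is elliptic, these are all the components.

Restricting the class of $h'\in C_c^\infty(G(E')\sigma)$ to this fibre gives its twisted orbital integrals. For elliptic $a$, summing over the components and passing to the limit over $m$ defines a functional $SO_a\colon H'\to\Lambda$. It extends the stable orbital integral. It satisfies $SO_a\circ b=\varepsilon(b)SO_a$, because the maps $q_J$ are finite étale on this fibre.

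**Lemma 4.5.** If $u\in H'$ satisfies $eu=u$, then its regular orbital integrals vanish off the elliptic set and are constant on each elliptic stable class.

*Proof.* By Lemma 4.1, a nonzero multiple of $u$ is integral and killed by all $b_j-\varepsilon(b_j)$. By Lemma 4.2, its restriction to $\mathcal M'_a$ is killed by $(t_\lambda-1)^{|\Omega|}$ for every $\lambda\in X_*(T_a)$. If $a$ is not elliptic, some $\lambda$ has infinite order in $X_*(T_a)_\Gamma$, and then $t_\lambda-1$ is injective on finitely supported functions. If $a$ is elliptic, each $t_\lambda$ has finite order, so it fixes the restriction. ∎

We say that $h\in C_c^\infty(G(E))$ and $h'\in C_c^\infty(G(E')\sigma)$, both supported on the regular semisimple set, *match* if they have the same stable orbital integrals. By the ordinary and twisted Weyl integration formulas, this means that the associated measures have the same pushforward to $\mathfrak c(E)$.

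**Theorem 4.6.** Let $\varphi$ be irreducible. If $h$ and $h'$ match, then $SO_a(eh)=SO_a(eh')$ for every elliptic regular $a$.

*Proof.* We may assume that $h$ and $h'$ are integral. Fix an excursion operator $z$ for $W_E$ over $O$, with representation $V$ and elements $(w_i)_{i\in I}$. Choose integers $c_i$ lifting $\tilde\chi(w_i)$. For $n\equiv1\pmod{\tilde r}$, let $z_n$ be the excursion operator for $\tilde W$ with elements $(w_i,nc_i)$. We first show that for every $m$ there is an $n$ such that
$$SO_a(z^jh)\equiv SO_a(z_n^jh')\pmod{\ell^m}\qquad\text{for all }j\ge0.\tag{4.1}$$

*Step 1: the comparison isomorphism.* Let $n\equiv1\pmod{\tilde r}$ be a large power of $\ell$. The complex $K'_V$ is the pullback of $K_V$ along the map $A''\to B\mathcal P$ given by $\mathcal T$. The map $[n]$ identifies $\mathcal T$ with its pushout along multiplication by $n$. So Lemma 3.3 gives an isomorphism $\Psi\colon K_V\cong K'_V$ on $A''$.

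On cohomology sheaves, $\Psi$ is twisting by $[n]t$ for any local section $t$ of $\mathcal T$. By Lemma 4.4, it carries the descent datum of $K_V$ along the $i$-th leg to $F_i^n$. Over the diagonal we similarly have $\Psi\colon K_1\cong K'_1$. After increasing $n$, these isomorphisms commute with creation and annihilation, again by Lemma 3.3.

*Step 2: parallel transport.* Fix a geometric point of the diagonal. Say that classes $u\in H$ and $u'\in H'$, taken modulo $\ell^m$, *correspond* if $\Psi$ identifies their images in $H^0_c(\mathfrak c(E),K_1)$. We claim that $zu$ and $z_nu'$ then correspond.

Let $L$ be the preimage of the allowed locus of legs in the $W_E^I$-torsor over $(\mathrm{Div}^1_E)^I$. It is connected. Indeed, at each finite level it is obtained from a power of a connected smooth curve by removing locally finitely many sections of coordinate projections, and by purity this does not change $H^0$.

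Let $\mathcal H$ be $H^0$ of the $!$-pushforward of $K_V$ to $L$. The pushforward of $\mathcal F_V$ has constant cohomology sheaves on $L$. Sheaves with a finite filtration by constant sheaves are stable under kernels, cokernels and extensions, so $\mathcal H$ is such a sheaf. In particular, a section of $\mathcal H$ that vanishes at one point is zero.

The creations of $u$ and $u'$ extend to sections of the constant sheaves $H^0\operatorname{Tr}(T_V)$ and $H^0\operatorname{Tr}(\sigma T_V)$. Their images in $\mathcal H$ agree at the diagonal point, hence everywhere. Apply $(w_i)$ to the first section and $(w_i,nc_i)$ to the second. By Step 1 the results agree where the legs are distinct, hence again everywhere. Restricting to the diagonal and annihilating proves the claim.

*Step 3: $h$ and $h'$ correspond.* Since $\mathfrak c(E)$ is locally profinite, we can check this on the stalk at each regular $a$. The stalk is $\Lambda_m[\pi_0\mathcal M_a]/\mathfrak m$, and $X_*(T_a)_\Gamma$ acts on it unipotently by Lemma 4.2. The torsion subgroup has order prime to $\ell$, so it acts trivially. For large $n$, so does $nX_*(T_a)$.

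Thus the image of $h$ is its stable orbital integral times the class of any component with Newton point zero, and similarly for $h'$. If $a$ is not a norm, both images vanish. Otherwise, twisting by $t$ shifts Newton points by the Newton point of some $\lambda\in X_*(T_a)$, and twisting by $[n]t$ shifts them by that of $n\lambda$. So $\Psi$ identifies the two classes.

For elliptic $a$, twisting permutes the components, so corresponding classes have the same $SO_a$. This proves (4.1).

*Step 4: conclusion.* Choose an open subgroup of wild inertia, normal in $W_E$ and killed by $\varphi$ and $\tilde\chi$, such that $h$ and $h'$ come from the direct factors on which it acts trivially [FS, Proposition IX.5.1]. We work with parameters trivial on this subgroup.

Rationally, every function on the stack of parameters is an excursion operator [FS, §VIII.3]. So we can choose $z$ equal to $c$ times the idempotent of $\varphi$ in $\mathrm{Par}_G$, with $0\ne c\in O$.

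Let $B$ be the ring of functions on $Z^1(\tilde W,\check G)/\check G$ modulo the $b_j-\varepsilon(b_j)$. It is noetherian. By Lemma 4.1, its closed points are the semisimple parameters with $s=1$. So $z_n-ce$ is nilpotent in $B$, and $eB=\Lambda$. Hence $z_n^j=c^je$ in $B$, for an exponent $j$ independent of $n$. The same holds over $E$. Now (4.1) gives $c^jSO_a(eh)\equiv c^jSO_a(eh')$ modulo $\ell^m$ for every $m$. ∎

## 5. The case of irreducible parameters

Let $G$ and $\ell$ be arbitrary again, and let $\varphi$ be irreducible. Over its connected component, $\mathcal D(\mathrm{Bun}_G)$ is a product of supercuspidal Bernstein blocks on basic strata [FS, §X.2].

Let $\mathcal R_\varphi$ be the real vector space with orthonormal basis the irreducible representations of $G(E)$ with parameter $\varphi$. For $v\in\mathcal R_\varphi$, let $\Theta_v$ be its character and let $\mathrm{wh}(v)$ be the sum of its coordinates at $\psi$-generic representations. Let $\mathcal R_\varphi^{\mathrm{st}}$ be the subspace on which $\Theta_v$ is stable on the elliptic set. We consider the following property, which does not depend on $\ell$.

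> **(N)** $\mathcal R_\varphi^{\mathrm{st}}$ is a line, and its unit vectors $v$ satisfy $|\bar S_\varphi|\,\mathrm{wh}(v)^2=1$.

**Proposition 5.1.**

1. The operator $|\bar S_\varphi|^{-1}\mathcal O(\bar S_\varphi)*-$ is the orthogonal projection onto $\mathcal R_\varphi^{\mathrm{st}}$. This space has a basis of non-negative unit vectors $v_i$ whose supports partition the representations. Each $|\bar S_\varphi|\,\mathrm{wh}(v_i)^2$ is an integer.
2. If (N) holds for all parameters in the component of $\varphi$, then Theorem 1.2 holds over that component.

*Proof.* Each Bernstein variety is finite étale over the coarse space of the component, by compatibility with unramified twists. So the fibre of the category over $\varphi$ is semisimple, with simple objects the irreducible representations with parameter $\varphi$. It carries an action of $\operatorname{Rep}(S_\varphi)$, and $\operatorname{Rep}(\bar S_\varphi)$ preserves the trivial stratum.

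For $\rho\in\operatorname{Rep}(\bar S_\varphi)$, let $m_\rho$ be the matrix of total dimensions of $\operatorname{Hom}^*(\pi',\rho*\pi)$, and let $m_\rho^\pm$ be the matrix of Euler characteristics. Both are block diagonal. The blocks are the Hecke orbits, which are finite. Since $m_{\rho^\vee}$ is the transpose of $m_\rho$, the matrix $m_\rho$ is normal, and its eigenvalues are character values of $\rho$. So it has norm at most $\dim\rho$.

Let $V$ be a representation of $\check G/Z(\check G)^\Gamma$, and let $\gamma$ be elliptic and strongly regular with centralizer $T_\gamma$. By [HKW22, §6.5],
$$\Theta_{T_V\pi}(\gamma)=\sum_{\lambda\in X_*(T_\gamma)}\dim V[\lambda]\cdot\Theta_\pi(\gamma_\lambda),$$
where $\gamma_\lambda$ is the stable conjugate with invariant $\lambda$. As observed in [Fu24], it follows that $v$ is stable if and only if $m_V^\pm v=(\dim V)v$ for all $V$.

The constant term of the local character expansion is a fixed nonzero multiple of the formal degree [HC99]. So the positive vector $d$ of formal degrees on an orbit satisfies $\langle d,m^\pm_Vd\rangle=\dim V\,|d|^2$. We have $m_V^\pm\le m_V$ entrywise, and $m_V$ has norm at most $\dim V$. Hence $m^\pm_V=m_V$. Every $\rho$ occurs in some $V$, so $m^\pm_\rho=m_\rho$.

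Thus $m=m_{\mathcal O(\bar S_\varphi)}$ is $|\bar S_\varphi|$ times the orthogonal projection onto $\mathcal R^{\mathrm{st}}_\varphi$. It has positive entries on each orbit, so it has rank one there by Perron–Frobenius. Finally, $|\bar S_\varphi|\,\mathrm{wh}(v_i)^2$ is the sum of the entries of $m$ over pairs of generic members of the orbit. This proves (1).

Assume (N). Then there is one orbit, it has exactly one generic member $\pi$, and $\operatorname{Hom}^*(\pi,\mathcal O(\bar S_\varphi)*\pi)$ is one-dimensional. The fibre of $\mathcal W$ is $\pi$. Representations that are nontrivial on $Z(\check G)^\Gamma$ move $\pi$ to other components of $\mathrm{Bun}_G$. So $\rho\mapsto\rho*\pi$ is fully faithful. It generates, because every simple object can be moved to the trivial stratum. Thus $-*\mathcal W$ is an equivalence on every fibre, and hence an equivalence by Nakayama's lemma. Parts (2) and (3) of Theorem 1.2 are clear on this component. ∎

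**Lemma 5.2.** If (N) holds for the simply connected cover $G_{\mathrm{sc}}$ of the derived group and the induced parameter $\varphi_{\mathrm{sc}}$, then it holds for $G$ and $\varphi$.

*Proof.* Passing to a $z$-extension changes neither $\mathcal R_\varphi$ nor $\bar S_\varphi$. So we may assume $G_{\mathrm{sc}}\subset G$. The characters of $G(E)/G_{\mathrm{sc}}(E)$ are then identified with $H^1(W_E,Z(\check G))$.

Extend a representation with parameter $\varphi_{\mathrm{sc}}$ to an irreducible representation of $G(E)$ containing it. A suitable twist has parameter $\varphi$, so $\mathcal R_\varphi\ne0$.

Each restriction $\operatorname{Res}v_i$ is a positive multiple of the stable unit vector $v_{\mathrm{sc}}$. By Clifford theory, $\langle\operatorname{Res}v_i,\operatorname{Res}v_j\rangle$ is the number of characters $\omega$ with $v_j\otimes\omega=v_i$. So the group of characters fixing $\varphi$ permutes the $v_i$ transitively. That group has order $|S_{\varphi_{\mathrm{sc}}}|/|\bar S_\varphi|$. If there are $n$ vectors $v_i$, then
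$$\mathrm{wh}(v_i)^2=|\operatorname{Res}v_i|^2\,\mathrm{wh}(v_{\mathrm{sc}})^2=\frac1{n|\bar S_\varphi|}.$$
The integrality in Proposition 5.1 forces $n=1$. ∎

For the rest of the section, $G$ is semisimple and simply connected. The next lemma contains twisted forms of two standard facts. Part (2) is a case of the twisted Rodier formula of Konno and Varma; we give the argument because we need the constant.

**Lemma 5.3.** Let $\Pi$ be a virtual finite length representation of $G(E')\rtimes\langle\sigma\rangle$, with twisted character $\Theta'$.

1. The orbital integral of $[\Pi]$ at an elliptic regular $x\in G(E')\sigma$ is $\overline{\Theta'(x)}$, if the centralizer has volume $1$.
2. Suppose that $\Theta'(\delta\sigma)=\Theta(N\delta)$ for regular $\delta$ near $1$, where $\Theta$ is a linear combination of characters of $G(E)$ that is stable near $1$. Then $\operatorname{tr}(\sigma\,|\,\operatorname{Hom}(\mathcal W',\Pi))=\mathrm{wh}(\Theta)$.

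*Proof.* (1) The resolution of $\Pi$ by chains on the building [SS97] is $\sigma$-equivariant. So the orbital integral is the alternating sum of the traces of $x^{-1}$ on the terms attached to the finitely many $x$-stable facets. This sum is locally constant in $x$.

The chains on a finite convex subcomplex resolve a finite-dimensional subspace of $\Pi$, and these subspaces exhaust $\Pi$ [MS10, Theorem 2.4]. Apply the Hopf trace formula to subcomplexes that are stable under a compact open subgroup containing $x$. It identifies the sum with $\Theta_\Pi(x^{-1})=\overline{\Theta'(x)}$.

(2) Let $Y\in\mathfrak g(E)$ be the regular nilpotent element attached to $\psi$ and an additive character $\psi_0$, and let $\varpi$ be a uniformizer of $E$. By [MW87], [Var14], there are a lattice $L\subset\mathfrak g(E')$ and characters $\chi_n$ of $\exp(\varpi^nL)$ with two properties:

- for large $n$, the $\chi_n$-eigenspace of $\Pi$ is identified with $\operatorname{Hom}(\mathcal W',\Pi)$, after conjugation by an element of $T(E)$;
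- $\chi_n(\exp X)=\psi_0\langle\varpi^{-2n}Y,\operatorname{Tr}X\rangle$, up to a factor invariant under $\varpi^{n+c}L$ with $c$ fixed.

All choices can be made $\sigma$-invariant, since $Y$ is defined over $E$. So the trace in question is the average of $\chi_n^{-1}(\delta)\Theta'(\delta\sigma)$.

By the inverse function theorem, $N(\exp X)$ is conjugate to $\exp\eta(X)$, for an analytic map $\eta$ into $\mathfrak g(E)$ with differential $\operatorname{Tr}$ at $0$. So the trace equals $\Theta(f_n)$, where $f_n$ is the pushforward of $\chi_n^{-1}$ along $\eta$. If $\xi$ is a non-regular nilpotent element, then
$$|\xi-\varpi^{-2n}Y|\ge\epsilon\max(|\xi|,|\varpi^{-2n}|)$$
for a fixed $\epsilon>0$. By non-stationary phase, the Fourier transform of $f_n$ vanishes at all such $\xi$ once $n$ is large. So only regular orbits contribute to $\Theta(f_n)$.

Their coefficients in the expansion of $\Theta$ are equal by stability, and they are proportional to $\mathrm{wh}(\Theta)$ by [MW87], [Var14]. Thus the trace is $a_n\mathrm{wh}(\Theta)$, with $a_n$ independent of $\Pi$.

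To find $a_n$, take the principal series induced from the trivial character, over $E'$ and over $E$. The fixed point formula on the flag variety shows that they satisfy the hypothesis. The element $\sigma$ acts trivially on the Whittaker space, which comes from the open cell. So $a_n=1$. ∎

**Proposition 5.4.** Let $E'/E$ be divisible and $\varphi$ irreducible. Suppose that $\varphi'$ is of Langlands–Shahidi type and that Theorem 1.2 holds near $\varphi'$ for all $\ell$. Then (N) holds for $\varphi$. Moreover, $\Theta'(\delta\sigma)=\Theta_v(N\delta)/\mathrm{wh}(v)$ for all regular $\delta\sigma$, with $\Theta'$ as in Lemma 2.5.

*Proof.* Since (N) is independent of $\ell$, we may take $\ell$ as in Section 4. By Proposition 5.1 and (T2), we have $eh=\sum_i\Theta_{v_i}(h)v_i$, and the sum is finite for each $h$. Combine this with Theorem 4.6 and Lemmas 2.5, 4.5 and 5.3(1). For matching $h,h'$ and elliptic $\gamma=N\delta$ we get
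$$\sum_i\Theta_{v_i}(h)\,\overline{\Theta_{v_i}(\gamma)}=|S_\varphi|^{-1}\,\Theta'(h')\,\overline{\Theta'(\delta\sigma)}.\tag{5.1}$$

The function $\Theta'$ is nonzero on the elliptic set. Indeed, it is locally integrable [Clo87], we have $\Theta'([\Pi])\ne0$, and the non-elliptic regular orbital integrals of $[\Pi]$ vanish.

Every elliptic regular element is a norm. So as $h$ ranges over the functions supported on the elliptic set, the right side of (5.1) spans exactly one line. Supercuspidal characters are linearly independent on the elliptic set. Hence there is exactly one $v_i=v$, and $\Theta'(\delta\sigma)=c\,\Theta_v(N\delta)$ on the elliptic set for some $c\ne0$.

Now (5.1) says that $\Theta'(h')=(|S_\varphi|/\bar c)\,\Theta_v(h)$ for all matching pairs. Elliptic pairs give $|c|^2=|S_\varphi|$. General pairs show that $\Theta_v$ is stable and that $\Theta'(\delta\sigma)=c\,\Theta_v(N\delta)$ everywhere. By Lemmas 5.3(2) and 2.5(1), $c\cdot\mathrm{wh}(v)=1$. This gives (N). ∎

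## 6. The case of reducible parameters of Langlands–Shahidi type

In this section we assume Theorem 1.2 for all proper Levi subgroups of $G$. Fix a proper standard Levi $M$ and let $u\colon\tilde Y\to Y$ be as in Lemma 2.2. We shrink $Y$ so that it is connected with affine coarse space.

Let $\mathcal D$ be the part of $\mathcal D(\mathrm{Bun}_G)$ over $Y$, and let $\tilde{\mathcal D}$ be its base change to $\tilde Y$. Thus $\tilde{\mathcal D}$ is the category of modules in $\mathcal D$ over the separable algebra $\mathcal B=u_*\mathcal O$. The functor $u_*$ is faithful, it is left and right adjoint to $u^*$, and $u^*u_*=\bigoplus_{w\in\Omega_M}w^*$.

Let $\mathfrak a$ be the $\Lambda$-span of the Newton points of basic elements of $B(M)$, modulo the center of $G$. Parabolic subgroups $P$ with Levi $M$ correspond to chambers in its rational form. The letter $\mu$ denotes a $\Gamma$-invariant character of $\check M$ that is trivial on $Z(\check G)$, and also the associated line bundle on $\tilde Y$. We write $V_\mu$ for the representation of extreme weight $\mu$.

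Call a vector bundle $\mathcal V$ on $\tilde Y$ *homogeneous* if $Z(\check M)^\Gamma$ acts on it by one character $\beta\in B(M)_{\mathrm{basic}}$. Let $\nu(\mathcal V)\in\mathfrak a$ be the Newton point of $\beta$, and let $b\in B(G)$ be the image of $\beta$. By the theorem for $M$, the object $\mathcal V*\mathcal W_M$ is a sum of shifted projective representations of $M_\beta(E)$. If $\nu(\mathcal V)$ lies in the closed chamber of $P$, put
$$I_P(\mathcal V)=i_{b!}\operatorname{Ind}_{P_\beta}^{G_b}(\mathcal V*\mathcal W_M)\in\mathcal D.$$

By Theorem 1.2(2) for proper Levi subgroups, $\mathcal D$ is generated by the $I_P(\mathcal V)$ together with supercuspidal Bernstein blocks on basic strata. We call the latter *cuspidal blocks*, and we will show that there are none.

**Lemma 6.1.**

1. Let $\mathcal U$ be a vector bundle on $Y$, and let $u^*\mathcal U=\bigoplus\mathcal U_\beta$ be the decomposition into homogeneous parts. Suppose that $\nu(\mathcal V)$ is deep enough in the chamber of $P$, depending on $\mathcal U$. Then the graded pieces of $\mathcal U*I_P(\mathcal V)$ for the stratification of $\mathrm{Bun}_G$ are the $I_P(\mathcal U_\beta\otimes\mathcal V)$. This is natural and compatible with tensor products.
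2. Let $\tau$ be a representation of $G_b(E)$, with $\nu_b$ in the closed chamber of $P$, and let $\mu$ lie in the open chamber. Then $T_{V_\mu}i_{b!}\tau$ is supported on strata with Newton point at most $\nu_b+\mu$. If its component of $\mathrm{Bun}_G$ has a stratum with Newton point $\nu_b+\mu$, the stalk there is a shifted Jacquet module of $\tau$ with respect to $M$.

*Proof.* (1) This is the computation in the proof of [FS, Theorem IX.7.2], applied to each target stratum. Far from the walls, the Harder–Narasimhan reduction of $\mathcal E_b$ induces, on any bounded modification, a coarsening of the Harder–Narasimhan reduction. So between these strata the Hecke stack of $G$ is that of $P$. Pushing $\mathcal S_V$ forward to the Hecke stack of $M$ gives its constant term, which is the Satake sheaf of $V|_{\check M}$.

This is compatible with convolution, fusion and the Weil group actions. It therefore extends from tautological bundles to their direct summands, and every vector bundle on $Y$ is such a summand.

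(2) Consider a modification of $\mathcal E_b$ bounded by $\mu$, and transport its Harder–Narasimhan reduction to $\mathcal E_b$. The degree drops by at most $\mu$, and the result has degree at most $\nu_b$. This gives the bound.

In the case of equality we get a $P$-reduction of $\mathcal E_b$ of degree $\nu_b$, and the modification is its twist by $\mu$. Such reductions refine the Harder–Narasimhan reduction and form the set $G_b(E)/P_\beta(E)$. So, up to cohomologically contractible unipotent groups, the correspondence between the two strata is
$$[*/G_b(E)]\leftarrow[*/P_\beta(E)]\to[*/M_\beta(E)].$$
It lies in the open Schubert cell, where $\mathcal S_{V_\mu}$ is a shifted constant sheaf. ∎

Let $\mathbb K$ be the fraction field of the subring of $\mathcal O(Y)$ coming from the maximal split central torus of $G$. After localizing to $\mathbb K$, every cuspidal block becomes semisimple.

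**Lemma 6.2.**

1. There is an $\Omega_M$-equivariant element $\mathrm{Deg}\in\operatorname{End}(\mathrm{id}_{\tilde{\mathcal D}})\otimes\mathfrak a$ such that $\mathrm{Deg}(\mathcal V*F)=\mathcal V*\mathrm{Deg}(F)+\nu(\mathcal V)$ for all homogeneous $\mathcal V$.
2. A sum of cuspidal blocks of $\mathcal D_{\mathbb K}$ that is stable under $u_*u^*$ is zero.

*Proof.* Let $\Lambda\{1\}$ be the local system on $\mathrm{Div}^1$ given by the cyclotomic character. Chern classes of line bundles on the divisor take values in it, and $\Lambda\{1\}[2]$ is the dualizing complex. The cohomology $H^*(W_E,\Lambda\{1\})$ has as basis a Kummer class $\varkappa$ in degree $1$ and the class $[\mathrm{pt}]$ in degree $2$. The line bundle of a varying divisor is the twist of $\mathcal O(1)$ by the Lubin–Tate $E^\times$-torsor. So the diagonal of $(\mathrm{Div}^1)^2$ has class
$$[\Delta]=[\mathrm{pt}]\boxtimes1\pm\varkappa\boxtimes\mathrm{val}.\tag{6.1}$$

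Let $\kappa$ be the Killing form on $X_*(T)$. On a bounded part of the local Hecke stack there is a class $c\in H^2(\Lambda\{1\})$ with the following property. On the component $\lambda$ of the Hecke stack of $T$, it is the Chern class of the line bundle $\kappa(\lambda)$ at the leg, up to a class from $\mathrm{Div}^1$.

To construct $c$, note that the geometric cohomology agrees with that of the Witt vector Hecke stack [FS, §VI.6]. There we take the determinant line bundle of the adjoint representation [BS17]. Restriction to the fixed points shows that its class is Weil invariant. It lifts to an absolute class, because the odd cohomology vanishes and $W_E$ has cohomological dimension $2$.

The fusion product of $\mathcal S_V$ and $\mathcal S_{V'}$ is a convolution in either order, so $c$ acts on it through $\mathcal S_V$ in two ways. These agree off the diagonal. By purity for locally acyclic sheaves, their difference is the Gysin pushforward from $\Delta$ of some $C\in\operatorname{End}_{\check G}(V\otimes V')$.

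Apply the constant term to $T$. A modification of type $\lambda'$ at the second leg changes the Chern class of $\kappa(\lambda)$ at the first leg by $\kappa(\lambda,\lambda')[\Delta]$. So, after fixing the sign of $c$, the diagonal block of $C$ on $V[\lambda]\otimes V'[\lambda']$ is the scalar $\kappa(\lambda,\lambda')$.

The class $c$ gives a natural transformation $T_V\to T_V\{1\}[2]$ on $\mathcal D$. We obtain one on $\tilde{\mathcal D}$ by evaluating on $u_*F$, applying $u^*$, and taking the component at $w=1$. This operation commutes with Hecke operators and with morphisms in $\tilde{\mathcal D}$.

On $\tilde{\mathcal D}$, the functor $T_{V_\mu}$ has a Weil equivariant summand $T_\mu$, given by the invertible functor $\mu*-$. The corresponding block of $c$ is a class
$$c_\mu(F)=D_\mu(F)\,[\mathrm{pt}]+\partial_\mu(F)\,\varkappa,\qquad D_\mu(F)\in\operatorname{End}^0(F),\quad\partial_\mu(F)\in\operatorname{End}^1(F).$$

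(1) Restrict the second leg to a point. The formula for $C$ gives
$$D_\mu(\mathcal V*F)=\mathcal V*D_\mu(F)+\kappa(\mu,\nu(\mathcal V))$$
for homogeneous summands $\mathcal V$ of tautological bundles, hence for all homogeneous $\mathcal V$. Choose characters $\mu$ for which the $\kappa(\mu,-)$ form a basis of $\mathfrak a^*$. This defines $\mathrm{Deg}$, and we average it over $\Omega_M$.

(2) Suppose the sum is nonzero. Let $F$ be an indecomposable summand of $u^*Q$, for a simple object $Q$ in it. Then $u_*F$ lies in a semisimple category. So for every $f\colon F\to F[i]$ there is an $f'$ with $ff'f=f$: find it in $\mathcal D_{\mathbb K}$ and take its component at $w=1$. Hence every nonzero $f$ is an isomorphism. By boundedness, $\operatorname{End}^*(F)$ is a division algebra in degree $0$.

A cuspidal block is supported on the central twists of a single parameter. Since $\mu$ is trivial on $Z(\check G)$, the Weil group therefore acts on $T_\mu F$ by a character with values in $\Lambda^\times$. It follows that $c_\mu(T_\mu F)$ and $T_\mu c_\mu(F)$ are both multiples of $[\mathrm{pt}]\boxtimes1$. Their difference is $\kappa(\mu,\mu)[\Delta]$. For $\mu\ne0$ this contradicts (6.1). ∎

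**Proposition 6.3.** Theorem 1.2 holds over $Y$.

*Proof.* *Step 1: an object for each chamber.* The bundle $u^*\mathcal B$ is a sum of copies of $\mathcal O$ indexed by $\Omega_M$. By Lemma 6.1(1), projection to the identity factor makes $I_P(\mathcal V)$ a $\mathcal B$-module $\tilde I_P(\mathcal V)$ when $\nu(\mathcal V)$ is deep.

For homogeneous $\mathcal V'$, the object $\mathcal V'*\tilde I_P(\mathcal V)$ is cut out of $u_*\mathcal V'*I_P(\mathcal V)$ by the separability idempotent. The same lemma identifies it with $\tilde I_P(\mathcal V'\otimes\mathcal V)$. Up to twists by characters $\mu$, sums and summands, there are only finitely many $\mathcal V'$. So $X_P=\mu^{-1}*\tilde I_P(\mu)$, with $\mu$ deep, satisfies
$$u_*(\mathcal V*X_P)\cong I_P(\mathcal V)\quad\text{whenever }\nu(\mathcal V)\text{ is deep in the chamber of }P.\tag{6.2}$$
Since $u_*$ is faithful, $\operatorname{End}^0(X_P)=\mathcal O(\tilde Y)$. Put $d_P=\mathrm{Deg}(X_P)\in\mathcal O(\tilde Y)\otimes\mathfrak a$.

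*Step 2: linking to strata near the walls.* Localize at the generic point $\eta$ of the coarse space of $Y$, where every $I_P(\mathcal V)$ is semisimple. We claim that
$$\operatorname{Hom}^*(u^*Q,\mathcal V*X_P)\ne0$$
for each simple summand $Q$ of $I_P(\mathcal V)_\eta$.

For deep $\mu$, Lemma 6.1(2) gives a nonzero map from $T_{V_\mu}Q$ to a shift of $I_P(\mu\otimes\mathcal V)$. By (6.2), $u^*Q$ has a nonzero map to a shift of $(\mathcal U^\vee\otimes\mu\otimes\mathcal V)*X_P$, for some homogeneous part $\mathcal U$ of $V_\mu$.

Suppose $\mathcal U\neq\mu$. Then the weight $\nu'$ of this bundle is strictly larger than $\nu(\mathcal V)$. Twisting by a deep $\mu'$ gives a nonzero map from $T_{V_{\mu'}}Q$ to a sheaf on a stratum with Newton point $\nu'+\mu'$. But $T_{V_{\mu'}}Q$ is supported on the open set of Newton points at most $\nu(\mathcal V)+\mu'$. This contradiction proves the claim.

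*Step 3: the degree is the Newton point.* By the theorem for $M$ and heredity of Whittaker models, each closed point of $Y$ is the parameter of exactly one generic non-supercuspidal representation. So $\mathcal W_\eta$ is simple, with endomorphism ring the function field of the coarse space. Hence $\operatorname{End}^0(u^*\mathcal W_\eta)$ is the total fraction ring of $\mathcal O(\tilde Y)$.

Apply Step 2 with $Q=\mathcal W_\eta$, and with $\mathcal V$ the structure sheaf of each component of $\tilde Y$. We get $d_P=\mathrm{Deg}(u^*\mathcal W_\eta)$. So $d_P$ is independent of $P$ and equivariant. After subtracting it, we have $\mathrm{Deg}(X_P)=0$ for all $P$.

For an $\Omega_M$-invariant polynomial $f$ on $\mathfrak a$, the element $f(\mathrm{Deg})$ descends to the center of $\mathcal D$. By Step 2 it acts on $I_P(\mathcal V)_\eta$ by the scalar $f(\nu(\mathcal V))$. Endomorphism rings of projective representations are torsion free over the Bernstein center, so it acts by the same scalar on $I_P(\mathcal V)$.

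*Step 4: there are no cuspidal blocks.* The invariant polynomials act on each generator of $\mathcal D_{\mathbb K}$ through a finite $\mathbb K$-algebra. So $\mathcal D_{\mathbb K}$ is a product of factors indexed by orbits of degrees $d$, and each factor is stable under $u_*u^*$.

If $d$ is not of the form $\nu(\mathcal V)$, its factor consists of cuspidal blocks, so it vanishes by Lemma 6.2(2).

If $d$ is deep in the chamber of $P$, its factor is generated by cuspidal blocks and by the $I_P(\mathcal V)$ with $\nu(\mathcal V)=d$. By (6.2), the latter generate a subcategory stable under $u_*u^*$. Since basic strata are open, the cuspidal blocks form its left orthogonal. The functor $u_*u^*$ is self-adjoint, so it preserves this orthogonal, which therefore vanishes by Lemma 6.2(2).

Now let $Q$ be any simple cuspidal object. Its degree $d$ lies in the closed chamber of some $P$. For deep $\mu$, the object $u^*T_{V_\mu}Q$ has the summand $\mu*u^*Q$. So $T_{V_\mu}Q$ has a nonzero component of degree $d+\mu$, and hence a nonzero stalk with Newton point $d+\mu$. By Lemma 6.1(2) we get $d=0$, and this stalk is a Jacquet module of $Q$. That is a contradiction, which proves Theorem 1.2(2).

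*Step 5: the equivalence.* We can now decompose $\mathcal D$ and $\tilde{\mathcal D}$ by degree without localizing. A stratum is determined by its Newton point and its component, so the semi-orthogonal decomposition splits.

Fix $P$. If $d$ is deep in its chamber, the degree $d$ factor of $\tilde{\mathcal D}$ is generated by the $\mathcal V*X_P$ with $\nu(\mathcal V)=d$. Indeed, the other summands $w^*(\mathcal V*X_P)$ of $u^*I_P(\mathcal V)$ have different degrees. For the same reason, if $\mathcal V$ and $\mathcal V'$ have the same deep weight, then
$$R\mathrm{Hom}(\mathcal V*X_P,\mathcal V'*X_P)=R\mathrm{Hom}(I_P(\mathcal V),I_P(\mathcal V'))=R\mathrm{Hom}(\mathcal V,\mathcal V').$$
For different weights both outer terms vanish, by degree or by component. Twisting by $\mu$ moves every degree deep into the chamber. So $-*X_P\colon\operatorname{QCoh}(\tilde Y)\to\tilde{\mathcal D}$ is an equivalence.

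Choose $P$ so that the Jacquet module of $\mathcal W$ in Lemma 6.1(2) is $\mathcal W_M$ [BH03]. Let $\mathcal L$ be the perfect complex corresponding to $u^*\mathcal W$. It has weight zero. For $\mathcal V$ of weight zero and $\mu$ deep we have, $\mathcal O(\tilde Y)$-linearly and up to a fixed shift,
$$R\mathrm{Hom}(\mathcal L,\mathcal V)=R\mathrm{Hom}(T_{V_\mu}\mathcal W,I_P(\mu\otimes\mathcal V))=R\Gamma(\tilde Y,\mathcal V).$$
So $\mathcal L$ is a shifted line bundle. Thus $-*\mathcal W$ becomes an equivalence after the finite étale base change $u$, and hence is one. The statement about supports follows from Step 3 and Lemma 6.2(1). ∎

## 7. Application to supercuspidal $L$-packets

*Proof of Theorem 1.2.* We use induction on the dimension of the derived group, for all $E$ and $\ell$ at once. Proposition 6.3 treats the reducible parameters. By Proposition 5.1 and Lemma 5.2, it remains to prove (N) when $G$ is semisimple and simply connected.

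This is trivial for $G=1$. Otherwise, take the tower of Lemma 2.4. The theorem holds for the restriction of $\varphi$ to $E_k$, which is reducible. Applying Propositions 5.4 and 5.1 alternately gives it over $E_{k-1},\dots,E_0$. ∎

**Theorem 7.1.** Let $\varphi$ be an irreducible parameter of a quasi-split group $G$ over $E$.

1. There is exactly one $\psi$-generic irreducible representation $\pi_\varphi$ of $G(E)$ with parameter $\varphi$.
2. For $\rho\in\operatorname{Irr}(S_\varphi)$, the object $\rho*\pi_\varphi$ is a shift of an irreducible supercuspidal representation $\pi_\rho$ of $G_b(E)$. Here $b$ is the basic class given by the restriction of $\rho$ to $Z(\check G)^\Gamma$. The map $\rho\mapsto(b,\pi_\rho)$ is a bijection onto the fibre of $\varphi$.
3. The character $\Theta_\varphi=\sum_{\rho\in\operatorname{Irr}(\bar S_\varphi)}\dim\rho\cdot\Theta_{\pi_\rho}$ spans the stable combinations in the packet on $G(E)$.

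Consequently, every semisimple parameter is the parameter of a $\psi$-generic irreducible representation of $G(E)$.

*Proof.* Parts (1) and (2) restate the equivalence on the fibre over $\varphi$. By Proposition 5.1, $\Theta_\varphi$ spans the combinations that are stable on the elliptic set. A combination of discrete series characters that is stable on the elliptic set is stable [Art96, Theorem 6.1]. This gives (3).

A semisimple parameter is irreducible in some Levi $M$. Take the generic representation of $M(E)$ given by (1), and then the generic constituent of its parabolic induction. ∎

**Corollary 7.2.** Let $G$ be semisimple and simply connected, $E'/E$ divisible, and $\varphi$ irreducible. Then the complex $\Pi$ of Lemma 2.5 satisfies $\Theta'(\delta\sigma)=\Theta_\varphi(N\delta)$ for all regular $\delta\sigma$.

*Proof.* The restriction $\varphi'$ is of Langlands–Shahidi type, by the proof of Lemma 2.4. Apply Theorem 1.2 and Proposition 5.4, and note that $\mathrm{wh}(\Theta_\varphi)=1$. ∎
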